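\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,mathrsfs,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\trivlist\item[\hskip\labelsep{\itshape Proof.}]}
  {\nobreak\hfill$\square$\endtrivlist}
\renewcommand\theenumi{(\roman{enumi})}
\renewcommand\labelenumi{\theenumi}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\NN{\mathbb N}
\newcommand\cO{\mathcal O}
\newcommand\cK{\mathcal K}
\newcommand\sL{\mathscr L}
\newcommand\sP{\mathscr P}
\newcommand\sB{\mathscr B}
\newcommand\sZ{\mathscr Z}
\newcommand\bl{{\bm\lambda}}
\newcommand\SL{\mathrm{SL}}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\BD{\mathcal Gr}
\DeclareMathOperator\val{val}
\DeclareMathOperator\br{br}
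\DeclareMathOperator\pr{pr}

\begin{document}
\title{Mirković-Vilonen basis and theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $G$ be a simply connected semisimple group over $\mathbb C$. The tensor
products $V(\lambda_1)\otimes\cdots\otimes V(\lambda_r)$ of irreducible
representations of $G$ embed in a cluster algebra. For every $G$ and every
$r$, we show that their Mirković-Vilonen bases glue to the theta basis of
Gross, Hacking, Keel and Kontsevich. The case $G=\SL_2(\mathbb C)$ is a
theorem of Baumann and Demarais. The case $r=1$ confirms a prediction of
Baumann, Kamnitzer and Knutson, and Anderson and Kogan's conjecture that
cluster monomials belong to the Mirković-Vilonen basis.
\end{abstract}

\section{Introduction}
Let $G$ be a simply connected semisimple group over $\C$, with Borel
subgroup $B=TN$. To a tuple $\bl=(\lambda_1,\ldots,\lambda_r)$ of dominant
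weights we attach the tensor product
$V(\bl)=V(\lambda_1)\otimes\cdots\otimes V(\lambda_r)$ of irreducible
representations. Three theories propose distinguished vectors in this space.
\begin{itemize}
\item
Quantum groups give the dual canonical basis, which we take at $q=1$
(\cite{Lusztig}, chapter~27).
\item
The geometric Satake equivalence gives the Mirković-Vilonen (MV) basis,
made of classes of algebraic cycles in a convolution variety for the dual
group $G^\vee$ \cite{MV,GS}.
\item
Restriction to an affine space inside $(G/N)^r$ gives an embedding
$\Psi:V(\bl)\to\C[N^r]$. The target is a cluster algebra \cite{GY,SW}, for
which Gross, Hacking, Keel and Kontsevich \cite{GHKK} define theta
functions. These include the cluster monomials.
\end{itemize}

Baumann and Demarais \cite{BD} proved that for $G=\SL_2(\C)$ the MV basis
is the dual canonical basis, computed earlier in \cite{FK}. This equality
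fails for other groups \cite{FKK,BKK}. For $\SL_2(\C)$, however, the basis
in question is also the theta basis, and we show that in this form their
theorem holds without restriction.

\trivlist
\item[\hskip\labelsep{\bfseries Theorem.}]
\itshape
For every $G$, $r$ and $\bl$, the map $\Psi$, suitably normalized, sends
the MV basis of $V(\bl)$ onto the set of theta functions contained in
$\Psi(V(\bl))$. Each theta function in $\C[N^r]$, and in particular each
cluster monomial, is obtained for some $\bl$.
\upshape
\endtrivlist

The normalization is a choice of root vectors and of highest weight
covectors, made once for all $\bl$. Theorem~\ref{th:Main} is the precise
statement. It also says which theta function belongs to which cycle, and
that the multiplicities in the fusion of two MV cycles are counted by
broken lines. No generality is lost by our assumption on $G$, since MV
cycles only depend on the adjoint group of $G^\vee$.

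The result is new even for $r=1$. In that case, Baumann, Kamnitzer and
Knutson suggested the equality of the two bases on the strength of examples
(\cite{BKK}, sect.~1.5; see also \cite{Qin}, Question~7.1). Anderson and
Kogan had conjectured in type $A$ that cluster monomials are MV basis
elements (\cite{AK}, Conjecture~5.1). This was proved in \cite{BGL},
Proposition~7.2, for the seeds attached to certain reduced words, and other
special cases are computed in \cite{BDK,GKLX}. An instance of the conjecture
is listed as open in the recent paper \cite{Fei1}.

The proof avoids computing multiplicities, with two exceptions. In
sect.~\ref{se:Comb} we show that the theta basis is determined by one
cluster and by the vanishing of certain structure constants. In
sect.~\ref{se:MV} we recall the MV basis and express the product of two
basis vectors by a collision of cycles. In sect.~\ref{se:Geom} we describe
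MV cycles as sets of loops in the cluster variety of $G^\vee$. The exchange
relations of this variety restrict how two loops can collide, and this
yields the required vanishing.

Several ideas come from earlier work. Labelling MV cycles by valuations of
generic loops is due to Kamnitzer \cite{Kam} and Goncharov and Shen
\cite{GS}; we rederive the version we need by a Jacobian count familiar
from arc spaces \cite{ELM}. That theta functions are governed by rational
curves in the mirror variety is known from Keel and Yu \cite{KY} and Mandel
\cite{Mandel}; see also \cite{Fei2}. The configurations of
sect.~\ref{ss:Conf} are modelled on the tropicalizations of these curves,
and the induction in sect.~\ref{ss:Rig} on the uniqueness theorem for
scattering diagrams in \cite{GHKK}. Budur \cite{Budur} has recently defined
a mirror algebra by colliding formal loops in a log Calabi-Yau variety and,
under a smoothness assumption, identified it with that of Gross and Siebert.
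None of these curve-counting theorems is used below.

\section{Combinatorics and cluster algebra}
\label{se:Comb}
We denote by $\Lambda$ the weight lattice and by $\alpha_i$,
$\alpha_i^\vee$, $\varpi_i$ the simple roots, simple coroots and fundamental
weights. Let $w_0$ be the longest element of the Weyl group, $\ell$ its
length, and $\lambda^*=-w_0\lambda$.

\subsection{Seeds}
\label{ss:Seeds}
Choose root homomorphisms $x_i:\C\to N$ and matching $x_i^-:\C\to N^-$. Set
$\overline s_i=x_i(-1)x_i^-(1)x_i(-1)$, which defines lifts $\overline w$ of
the Weyl group elements, and set $\varphi_i(a)=x_i(a)\overline s_i$. For
$\omega$ dominant, let $v_\omega\in V(\omega)$ be a highest weight vector,
$v_\omega^*$ the dual weight covector, and
$\Delta_\omega(g)=v_\omega^*(gv_\omega)$. We write $\Delta_i$ for
$\Delta_{\varpi_i}$.

Put $n=r\ell$ and fix a concatenation $(i_1,\ldots,i_n)$ of $r$ reduced
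words for $w_0$, called blocks. Let $k^-$ and $k^+$ be the previous and the
next position carrying the letter $i_k$, with $k^-=0$ if there is no
previous one. Let $J$ be the set of $k$ for which $k^+$ exists. For
$\zeta\in\C^n$ we set
$$g_k(\zeta)=\varphi_{i_1}(\zeta_1)\cdots\varphi_{i_k}(\zeta_k),\qquad
A_k=\Delta_{i_k}(g_k),\qquad A_0=1.$$
Then $\Delta_i(g_k)=A_l$, where $l\leq k$ is the last position carrying $i$
(or $0$). Moreover $g_{j\ell}=u_1\overline w_0\cdots u_j\overline w_0$, where
$u_j\in N$ is a product of elements of all the positive root subgroups, with
parameters the $\pm\zeta_k$ of the $j$-th block. Thus $\C[\zeta]=\C[N^r]$.

Write the Gauss decomposition $g_k=n_k^-h_kn_k^+$ in $N^-TN$. From
$N\varphi_i(a)\subset\varphi_i(\C)N$ and
$\varphi_i(a)=x_i^-(1/a)\,a^{\alpha_i^\vee}x_i(-1/a)$ we get
\begin{equation}
\label{eq:Gauss}
h_k=h_{k-1}\Bigl(\frac{A_k}{A_{k^-}}\Bigr)^{\alpha_{i_k}^\vee},\quad
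n_k^-=n_{k-1}^-\,x_{i_k}^-(1/\tau_k),\quad\text{where}\quad
\tau_k=\frac{A_k}{A_{k^-}}\,\alpha_{i_k}(h_{k-1}).
\end{equation}
For $k\in J$ let $Y_k=\tau_{k^+}/\tau_k$. Let $M=\Z^n$, with basis
$(\varepsilon_k)$, and write $X^m=\prod_k(A_k/A_{k^-})^{m_k}$ for $m\in M$.
For $k\in J$, the exponent of $A_k$ in $X^m$ is $\deg_km=m_k-m_{k^+}$, and
\begin{equation}
\label{eq:ek}
Y_k=X^{e_k},\qquad e_k=\varepsilon_k+\varepsilon_{k^+}+
\sum_{k<l<k^+}\langle\alpha_{i_l}^\vee,\alpha_{i_k}\rangle\,\varepsilon_l.
\end{equation}
The $e_k$ are linearly independent and $\deg_ke_k=0$. For $k<l$ in $J$, the
pair $(\deg_ke_l,\deg_le_k)$ is $(-1,1)$ if $l=k^+$, it is
$(-\langle\alpha_{i_k}^\vee,\alpha_{i_l}\rangle,
\langle\alpha_{i_l}^\vee,\alpha_{i_k}\rangle)$ if $l<k^+<l^+$, and it is
zero otherwise. So if $\delta_k$ is the squared length of $\alpha_{i_k}$,
then
\begin{equation}
\label{eq:Skew}
\delta_k\deg_ke_l=-\delta_l\deg_le_k.
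\end{equation}
The functions $A_k$, mutable for $k\in J$, and the exponents of the $Y_k$
form the standard seed of $\C[\zeta]$. All its cluster variables are
polynomials in $\zeta$ \cite{GY,SW}. The next lemma is part of this theory;
we prove it in our conventions.

\begin{lemma}
\label{le:Seed}
\begin{enumerate}
\item
We have $A_k=\zeta_kA_{k^-}+F_k$ with
$F_k\in\C[\zeta_1,\ldots,\zeta_{k-1}]$. The $A_k$ are irreducible and
pairwise non-proportional, and the $\zeta_k$ are Laurent polynomials in them.
\item
For $k\in J$, the ring $\C[\zeta][A_l^{-1}:l\neq k]$ is generated by $A_k$,
$(1+Y_k)/A_k$ and the $A_l^{\pm1}$ with $l\neq k$. In particular $Y_k=-1$
wherever $A_k$ vanishes and no other $A_l$ does.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $i=i_k$. The formula in (i) holds with
$F_k=\Delta_i(g_{k-1}\overline s_i)$. It implies all of (i) except
irreducibility when $k^-\neq0$. By induction, at a general zero of $A_{k^-}$
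the only vanishing minor $\Delta_j(g_{k-1})$ is the one with $j=i$. There
$g_{k-1}\in N^-\overline s_iB$, so $F_k\neq0$. Hence $A_k$ is irreducible.

By \eqref{eq:Gauss}, the sum of the $1/\tau_l$ over $l\leq s$ with $i_l=i$
is $\Delta_i(\overline s_i^{\,-1}g_s)/\Delta_i(g_s)$. Taking $s=k^\pm$, we
see that $1/\tau_k+1/\tau_{k^+}$ lies in the ring considered in (ii). So
does $(1+Y_k)/A_k=(\tau_{k^+}/A_k)(1/\tau_k+1/\tau_{k^+})$.

Conversely, by (i) it suffices to generate
$\zeta_{k^+}=(A_{k^+}-F_{k^+})/A_k$. Let $S$ be the Laurent ring in the
$A_l$ with $l<k^+$ and $l\neq k$. By (i), $\zeta_l\in S[A_k]$ for $l<k^+$.
Hence $S$ embeds in the function field of the hypersurface $A_k=0$, and
$F_{k^+}=F+A_kF'$ with $F\in S$ and $F'\in S[A_k]$. Also $Y_k=A_{k^+}/U$ for
a monomial $U\in S$. Both $A_{k^+}-F$ and $A_{k^+}+U$ vanish on the
hypersurface, so $F=-U$ and $\zeta_{k^+}=U(1+Y_k)/A_k-F'$.
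\end{proof}

\subsection{Theta functions}
To keep track of $\bl$, we use the lattice $\sL=\Lambda^r\oplus M$. For
$p=(\bl,m)$ we write $X^p=X^\bl X^m$ in the group algebra $\C[\sL]$ and
$\deg_kp=\deg_km$. For $d\in\NN^J$, set
$$e(d)=\sum_kd_ke_k,\qquad\langle d,p\rangle=\sum_k\delta_kd_k\deg_kp.$$
Write $p\leq q$ if $q-p\in e(\NN^J)$. A series is \emph{pointed} at $p$ if
it is $X^p$ plus terms with exponents $q>p$. Cones and paths will be drawn
in the space $E\cong\R^J$, the quotient of $\sL\otimes\R$ by the common
kernel of the $\deg_k$. Non-proportional vectors $d\neq0$ define distinct
hyperplanes $d^\perp\subset E$.

We recall what we need from \cite{GHKK}, sects.~1, 3, 4 and 6. The
injectivity assumption made there is the independence of the $e_k$. The
seed has a scattering diagram, which is pulled back from $E$. Each wall is a
closed polyhedral cone in a hyperplane $d^\perp$, with $d$ primitive, and
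carries a series in $X^{e(d)}$. Only finitely many walls matter up to any
given order. The hyperplanes $\deg_k=0$, with the functions $1+X^{e_k}$, are
walls. Every other wall is \emph{outgoing}: it does not contain $e(d)$.

A broken line, traced backwards from its endpoint, moves with velocity equal
to its current exponent. It can bend only on a wall, and a bend on a wall in
$d^\perp$ subtracts a positive multiple of $e(d)$ from the exponent. It goes
to infinity with its initial exponent. The series $\vartheta_m$ is the sum of
the final monomials of the broken lines with initial exponent $m$ that end
at a generic point where all $\deg_k$ are positive. We set $\vartheta_0=1$
and $\vartheta_p=X^\bl\vartheta_m$.
\begin{itemize}
\item[(T1)]
The series $\vartheta_p$ is pointed at $p$, and equals $X^p$ if all
$\deg_kp\geq0$. Its part with exponents in $p+\NN e_k$ is
$X^p(1+X^{e_k})^{\max(0,-\deg_kp)}$.
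\item[(T2)]
We have $\vartheta_p\vartheta_{p'}=\sum_d\br(p,p';d)\,\vartheta_{p+p'+e(d)}$.
Here $\br(p,p';d)$ is a weighted count of pairs of broken lines with initial
exponents $p$, $p'$, with final exponents of sum $p+p'+e(d)$, and ending at a
generic point sufficiently close to this sum (\cite{GHKK},
Definition-Lemma~6.2 and Proposition~6.4).
\item[(T3)]
Cluster monomials are theta functions.
\end{itemize}

\subsection{Configurations}
\label{ss:Conf}
Let $\mathfrak m$ be the set of complex Puiseux series of positive
valuation. A \emph{configuration of type $(p,p',d)$} consists of
$x\in\mathfrak m\setminus\{0\}$, a finite set
$D\subset\mathfrak m\setminus\{0,x\}$ and a coloring $y\mapsto k(y)$ of $D$
by $J$, with $d_k$ points of color $k$, such that for each $y\in D$,
\begin{equation}
\label{eq:Bal}
\deg_{k(y)}\Bigl(\val(y)\,p+\val(y-x)\,p'+
\sum_{y'\in D\setminus\{y\}}\val(y-y')\,e_{k(y')}\Bigr)=0.
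\end{equation}
For $y\in D$ and $t\geq t_y=\max(\val(y),\val(y-x))$, put
$$Q(y,t)=\val(y)\,p+\val(y-x)\,p'+
\sum_{y'\in D}\min(t,\val(y-y'))\,e_{k(y')}.$$
Let $D(y,t)=\{y'\in D\mid\val(y-y')>t\}$ and let $d(y,t)\in\NN^J$ count its
colors. The sets $D(y,t_y)$ partition $D$. For $y'\in D(y,t)$ we have
$Q(y',t)=Q(y,t)$, so \eqref{eq:Bal} at $y'$ reads
$$\deg_{k(y')}\Bigl(Q(y,t)+\sum_{y''\in D(y,t)\setminus\{y'\}}
(\val(y'-y'')-t)\,e_{k(y'')}\Bigr)=0.$$
Multiply by $\delta_{k(y')}$ and sum over $y'$. The double sum cancels by
\eqref{eq:Skew}, leaving
\begin{equation}
\label{eq:Wall}
Q(y,t)\in d(y,t)^\perp.
\end{equation}

We call $(p,p',d)$ \emph{null} if there is no configuration of this type
and $\br(p,p';d)=0$. Fix a norm on $E$. For $Q\in E\setminus\{0\}$ and
$\epsilon>0$, set
$$\Gamma_\epsilon(Q)=\{tQ'\mid t>1/\epsilon,\ \|Q'-Q\|<\epsilon\}.$$
This open set is stable under addition.

\begin{lemma}
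\label{le:Null}
Let $d\in\NN^J\setminus\{0\}$.
\begin{enumerate}
\item
If $Q\notin d^\perp$ and $\epsilon$ is small, then $(p,p',d)$ is null for
all $p,p'\in\Gamma_\epsilon(Q)$.
\item
If $d$ has at least two nonzero entries, the same holds for some nonzero
$Q\in d^\perp$.
\item
For each $p\in\sL$, there are $Q\notin d^\perp$ and $\epsilon>0$ such that
$(p,p',d)$ is null for all $p'\in\Gamma_\epsilon(Q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Below, $d'$ runs over the nonzero vectors of $\NN^J$ bounded entrywise by
$d$. Let $\Pi=\sum_k[0,d_k]\,e_k$ and let $C$ be an open convex cone
containing $Q$. For small $\epsilon$ and $p,p'\in\Gamma_\epsilon(Q)$, the
sets $p+\Pi$ and $p'+\Pi$ lie in $C$. Then $C$ contains the points
$Q(y,t_y)$ of any configuration. It also contains the broken lines counted
by $\br(p,p';d)$, because it contains their endpoint and their velocities.

(i) Choose $C$ so that it only meets those $d'^\perp$ which contain $Q$. The
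bends of a pair of broken lines, or the sets $D(y,t_y)$ together with
\eqref{eq:Wall}, write $d$ as a sum of vectors $d'$ such that $d'^\perp$
meets $C$. This contradicts $\langle d,Q\rangle\neq0$.

(ii) Take $Q$ generic in $d^\perp$ and close to $e(d)$. For $d'$ not
proportional to $d$, we then have $\langle d',Q\rangle\neq0$ and
$\langle d',Q\rangle\langle d',e(d)\rangle\geq0$. Such $d'$ exist, so
$Q\neq0$. The walls in $d^\perp$ are outgoing, so $Q$ avoids the finitely
many that matter. We may thus choose $C$ so that it avoids these walls and
so that $C+\R_{\geq0}\,e(d)$ meets no $d'^\perp$ other than $d^\perp$. The
broken lines cannot bend, so $\br(p,p';d)=0$.

Given a configuration, fix $y\in D$. The step function $t\mapsto d(y,t)$ is
right continuous and is eventually a unit vector. So there is a least
$t\geq t_y$ for which $d(y,t)$ is not proportional to $d$. Then
$$Q(y,t)=Q(y,t_y)+\int_{t_y}^te(d(y,s))\,ds\in C+\R_{\geq0}\,e(d),$$
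which contradicts \eqref{eq:Wall}.

(iii) Take $Q$ generic and close to $p+e(d)$. Choose $C$ so that
$C'=C+\R_{\geq0}(p+e(d))$ meets no $d'^\perp$, and choose $\epsilon$ so that
$p'+[0,1]\,p+\Pi\subset C$ for $p'\in\Gamma_\epsilon(Q)$. The broken line with
initial exponent $p'$ stays in $C$, so it is straight. The other one then
leaves the endpoint with velocity $p+e(d)$ and cannot bend either. Hence
$\br(p,p';d)=0$.

In a configuration, $\val(y)\leq\val(y-x)$ would give $Q(y,t_y)\in C$,
against \eqref{eq:Wall}. So $\val(y)>\val(y-x)=\val(x)$ for all $y\in D$.
For $y$ of least valuation we get
$Q(y,t_y)=\val(x)\,p'+\val(y)(p+e(d))\in C'$, again against \eqref{eq:Wall}.
\end{proof}

\subsection{Rigidity}
\label{ss:Rig}
\begin{proposition}
\label{pr:Rig}
Let $\sP\subset\sL$ be stable under addition and let $(b_p)_{p\in\sP}$ be a
basis of a subalgebra $R\subset\C[\sL]$. Assume the following.
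\begin{enumerate}
\item
The map $(\deg_k)_{k\in J}:\sP\to\Z^J$ is onto. The set $\sP$ contains a
basis $\sB$ of $\sL$ such that $b_p=X^p$ for $p\in\sB$, and each $\deg_k$ is
$1$ on one element of $\sB$ and $0$ on the others.
\item
We have $b_pb_{p'}=\sum_{d\in\NN^J}c(p,p';d)\,b_{p+p'+e(d)}$ with
$c(p,p';0)=1$, and $c(p,p';d)=0$ unless a configuration of type $(p,p',d)$
exists.
\item
For each $k\in J$, the algebra $R$ contains an element $X^p(1+X^{e_k})$ with
$\deg_kp=-1$. In every element of $R$, the part where $\deg_k=-1$ is
divisible by $1+X^{e_k}$.
\end{enumerate}
Then $b_p=\vartheta_p$ for all $p\in\sP$.
\end{proposition}
\begin{proof}
We first show that $b_p$ is pointed at $p$. By (i) and (ii), if $q$ is a
nonempty sum of elements of $\sB$, then $X^q$ is $b_q$ plus basis vectors of
larger index. So for a linear combination of such $X^q$, the minimal
exponents and their coefficients are the minimal indices and their
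coefficients in the expansion on the basis. For suitable $q$, the element
$X^qb_p$ is such a combination, and it is $b_{p+q}$ plus basis vectors of
larger index. This proves the claim.

Next fix $k\in J$ and write the part of $b_p$ with exponents in $p+\NN e_k$
as $X^pF_p(X^{e_k})$. If all points have color $k$, equation \eqref{eq:Bal}
says $\val(y)\deg_kp+\val(y-x)\deg_kp'=0$. Hence
$$F_pF_{p'}=F_{p+p'}\quad\text{if $(\deg_kp)(\deg_kp')\geq0$ and
$\deg_k(p+p')\neq0$.}$$
Let $p_k\in\sB$ have $\deg_kp_k=1$. If $\deg_kp\geq0$, adding to $p$ first
$p_k$ and then enough elements of $\sB$ does not change $F_p$, and leads to a
point that can be reached from $p_k$ by adding elements of $\sB$. So $F_p=1$.
Adding elements of $\sB\setminus\{p_k\}$ shows in the same way that $F_p$
only depends on $\deg_kp$ when this number is negative. Thus
$F_p=F^{\max(0,-\deg_kp)}$ for a polynomial $F(t)$ with $F(0)=1$. The second
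half of (iii) shows that $1+t$ divides $F$. Expand the element
$X^p(1+X^{e_k})$ of (iii) on the basis: only indices $q\geq p$ occur, and the
terms with exponents in $p+\NN e_k$ show that $F$ divides $1+t$. So $F=1+t$.

By pointedness there are unique formal expansions
$b_p=\sum_d\beta_d(p)\,\vartheta_{p+e(d)}$, with $\beta_0=1$. By the previous
paragraph and (T1), $\beta_d=0$ if $d$ has exactly one nonzero entry. Suppose
that $d\neq0$ is minimal such that the function $\beta=\beta_d$ is not zero
on $\sP$. The coefficient of $\vartheta_{p+p'+e(d)}$ in $b_pb_{p'}$ is
$$\br(p,p';d)+\beta(p)+\beta(p')=c(p,p';d)+\beta(p+p').$$
So $\beta(p+p')=\beta(p)+\beta(p')$ whenever $(p,p',d)$ is null.

Call $Q\neq0$ regular if $\beta$ is additive on the semigroup
$\sP\cap\Gamma_\epsilon(Q)$ for some $\epsilon$. By (i) this semigroup has an
element $p_0$. It contains $p+jp_0$ for every $p\in\sP$ and large $j$, so it
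generates $\sL$. Hence $\beta$ agrees on it with a unique homomorphism
$\beta^Q:\sL\to\C$. Since $\Gamma_{\epsilon/2}(Q')\subset\Gamma_\epsilon(Q)$
for $Q'$ near $Q$, regularity is an open condition and $\beta^Q$ is locally
constant in $Q$.

By Lemma~\ref{le:Null}~(i), $\beta^Q$ is defined and constant on each side of
$d^\perp$. By Lemma~\ref{le:Null}~(ii), the two values are the same
homomorphism $\beta^*$. By Lemma~\ref{le:Null}~(iii), each $p\in\sP$
satisfies $\beta(p)=\beta(p+p')-\beta(p')=\beta^*(p)$ for a suitable large
$p'$. But $\beta$ vanishes on $\sB$ by (T1). So $\beta=0$, a contradiction.
\end{proof}

\section{The Mirković-Vilonen basis}
\label{se:MV}
\subsection{Recollection}
Let $\cO=\C[\![z]\!]$, $\cK=\C(\!(z)\!)$ and $\Gr=G^\vee(\cK)/G^\vee(\cO)$.
Let $L_\mu$ be the class of $z^\mu$, and set $\Gr^\lambda=G^\vee(\cO)L_\lambda$
and $T_\mu=N^{-,\vee}(\cK)L_\mu$. We write $|\bl|=\sum_j\lambda_j$, and
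$\rho$ for the half-sum of the positive coroots. The convolution variety
$\Gr_r^\bl$ is the set of chains
$$[h_1,\ldots,h_r]=(h_1L_0,\ h_1h_2L_0,\ \ldots,\ h_1\cdots h_rL_0),\qquad
h_j\in G^\vee(\cO)z^{\lambda_j}G^\vee(\cO).$$
It is smooth of dimension $2\rho(|\bl|)$. Let $\pr$ send a chain to its last
point. The irreducible components of $\pr^{-1}(T_\mu)$ are the MV cycles of
weight $\mu$. They have codimension $\rho(|\bl|+\mu)$ and form a set
$\sZ(\bl)_\mu$, and their classes $\langle Z\rangle$ form the MV basis of the
weight space $V(\bl)_\mu$. We take for $v_\lambda$ the class of the point
$L_\lambda$.

Letting the $j$-th modification take place at a point $x_j\in\C$ gives the
smooth Beilinson-Drinfeld family $\BD_r^\bl\to\C^r$. Its fiber is $\Gr_r^\bl$
at the origin and $\prod_j\Gr^{\lambda_j}$ where the $x_j$ are distinct. We
use four known facts; results of \cite{BGL} are numbered as in its first
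arXiv version.
\begin{itemize}
\item[(M1)]
Let $Z_j\in\sZ(\lambda_j)$ for each $j$. The closure in $\BD_r^\bl$ of the
constant family $\prod_jZ_j$ has fibers of dimension at most
$\sum_j\dim Z_j$. Its intersection product with the fiber at the origin is
the combination of (closures of) MV cycles that represents
$\langle Z_1\rangle\otimes\cdots\otimes\langle Z_r\rangle$ (\cite{BGL},
sect.~5, Proposition~5.10).
\item[(M2)]
Let $\bm\nu=(\lambda_1,\lambda'_1,\ldots,\lambda_r,\lambda'_r)$. Forgetting
every other point identifies an open subset of $\Gr_{2r}^{\bm\nu}$ with
$\Gr_r^{\bl+\bl'}$. Restriction of cycles to this subset is the tensor product
of the Cartan projections, normalized by
$v_\lambda\otimes v_{\lambda'}\mapsto v_{\lambda+\lambda'}$ (\cite{BD},
sect.~3.4).
\item[(M3)]
If $\pr(Z)\subset\overline{\Gr^\nu}$, then $\langle Z\rangle$ lies in the sum
of the isotypical components of highest weight $\leq\nu$ (\cite{BGL},
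Theorem~3.3 and its proof).
\item[(M4)]
Let $Z_1\in\sZ(\lambda_1)_{\mu_1}$ and $Z_2\in\sZ(\lambda_2)_{\mu_2}$. The
chains $[h_1,h_2]$ with $h_j\in N^{-,\vee}(\cK)z^{\mu_j}$ and $h_jL_0\in Z_j$
are dense in an MV cycle $(Z_1,Z_2)$. Its class is
$\langle Z_1\rangle\otimes\langle Z_2\rangle$ plus tensors whose second factor
has weight $<\mu_2$ (\cite{BGL}, Proposition~2.2 and Theorem~5.13).
\end{itemize}

\subsection{Multiplication}
The Cartan projections, applied factor by factor, make
$R=\bigoplus_\bl V(\bl)$ a commutative algebra. Let $\mathcal G\to\C$ be the
restriction of $\BD_{2r}^{\bm\nu}$ to the line of points $(0,x,\ldots,0,x)$.
Its fiber at $x\neq0$ is $\Gr_r^\bl\times\Gr_r^{\bl'}$. For $r=1$, the next
statement is the multiplication formula of \cite{BKK}.

\begin{proposition}
\label{pr:Fusion}
Let $Z\in\sZ(\bl)$ and $Z'\in\sZ(\bl')$. Take the closure in $\mathcal G$ of
the constant family $Z\times Z'$, intersect it with the divisor $x=0$, and
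restrict to $\Gr_r^{\bl+\bl'}$. The resulting cycle is the expansion of
$\langle Z\rangle\langle Z'\rangle$ on the MV basis.
\end{proposition}
\begin{proof}
Let $v=\bigotimes_j\langle Z_j\rangle$ and $v'=\bigotimes_j\langle Z'_j\rangle$
be tensor products of MV vectors. Consider the family that (M1) attaches to
$(Z_1,Z'_1,\ldots,Z_r,Z'_r)$. Its restriction to the origin represents
$v\otimes v'$ with the factors interleaved. We may compute it by restricting
first to $\mathcal G$ (\cite{Fulton}, Theorem~6.5). By the bound on the
fibers, this first intersection is proper and has no component over $x=0$.

Where the points of odd index differ from those of even index,
$\BD_{2r}^{\bm\nu}$ factorizes as $\BD_r^\bl\times\BD_r^{\bl'}$, and so does
our family. By (M1) and translation invariance, its restriction to
$\mathcal G$ is therefore, over $x\neq0$, the product of the cycles that
represent $v$ and $v'$. With (M2), this proves the assertion for these two
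cycles. It follows for $Z$ and $Z'$ by bilinearity.
\end{proof}

\subsection{The embedding}
Define $\Psi:R\to\C[\zeta]$ by
$$\Psi(v_1\otimes\cdots\otimes v_r)=\prod_{j=1}^r
v_{\lambda_j}^*\bigl(\overline w_0\,g_{j\ell}(\zeta)^{-1}v_j\bigr).$$

\begin{lemma}
\label{le:Psi}
The map $\Psi$ is an algebra homomorphism and is injective on each $V(\bl)$.
Every polynomial lies in some $\Psi(V(\bl))$.
\end{lemma}
\begin{proof}
The functions $gN\mapsto v_\lambda^*(\overline w_0g^{-1}v)$ identify $R$ with
$\C[(G/N)^r]$, graded by the right action of $T^r$. The map
$(\zeta,t)\mapsto(g_{j\ell}(\zeta)t_jN)_j$ identifies $\C^n\times T^r$ with
the set of $(F_1,\ldots,F_r)$ such that consecutive terms of
$(N,F_1,\ldots,F_r)$ are in general position. This is the nonvanishing locus
of a homogeneous element of $R$, and the three assertions follow.
\end{proof}

We now locate the functions $A_k$. An \emph{elementary datum} consists of a
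position $k$, say in the $j$-th block, and dominant weights $\omega$, $\nu_+$,
$\nu_-$ such that
$$w\omega=\nu_+-\nu_-,\qquad\text{where }
w=s_{i_{(j-1)\ell+1}}\cdots s_{i_k}.$$
We attach to it the tuple $\bl$ with $\lambda_j=\nu_-$, with
$\lambda_{j-1}=\nu_+^*$ if $j>1$, and with all other entries zero. We set
$\xi=\nu_+$ if $j=1$ and $\xi=0$ otherwise.

\begin{lemma}
\label{le:PRV}
Given an elementary datum, let $Z\in\sZ(\bl)_{\xi-\omega}$ satisfy
$\pr(Z)\subset z^\xi\,\overline{\Gr^{\omega^*}}$. Then $\Psi(\langle Z\rangle)$
is a nonzero multiple of $\Delta_\omega(g_k)$.
\end{lemma}
\begin{proof}
The module $V(\nu_+^*)\otimes V(\nu_-)$ contains $V(\omega^*)$ once, and its
other components have larger highest weights \cite{PRV}. Let $v$ be a lowest
weight vector of this component. Let $\phi=\phi_1\otimes v_{\nu_-}^*$, where
$\phi_1=v_{\nu_+^*}^*\circ\overline w_0$ is $N$-invariant. Let
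$g=g_{(j-1)\ell}\,u_j$, so that $g\overline w\in g_kN$. Since $\phi$ only sees
the extremal weight $-w\omega$, the function $\phi(g^{-1}v)$ is a multiple of
$\Delta_\omega(g\overline w)=\Delta_\omega(g_k)$.

If $j>1$, then $\langle Z\rangle$ is proportional to $v$ by (M3), and
$\Psi(v)=\phi(g^{-1}v)$. If $j=1$, let $Z_1=N^{-,\vee}(\cO)L_{-\nu_+}$ be the
lowest weight cycle of $V(\nu_+^*)$. Then $\pr$ maps $(Z_1,Z)$ into
$\overline{\Gr^{\omega^*}}$, so the class of $(Z_1,Z)$ is proportional to $v$.
By (M4), $\langle Z\rangle$ is proportional to $(\phi_1\otimes\mathrm{id})(v)$,
whose image by $\Psi$ is again $\phi(g^{-1}v)$. In both cases the multiple is
nonzero by Lemma~\ref{le:Psi}.
\end{proof}

\section{Geometry}
\label{se:Geom}
In this section we check that the MV basis satisfies the hypotheses of
Proposition~\ref{pr:Rig}.

\subsection{Notation}
We apply sect.~\ref{ss:Seeds} to the simply connected cover of $G^\vee$, with
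the same word. This gives $g_k^\vee$, $u_j^\vee$ (which we map to $G^\vee$) and
$A_k^\vee$, $\tau_k^\vee$, $Y_k^\vee$. We evaluate them on loops
$\zeta\in\cK^n$.

Given $(\bl,o)\in\Lambda^r\times\Z^n$, put $o_0=0$, $\kappa_0=\eta_0=0$ and
$$\kappa_j=w_0(\kappa_{j-1}+\lambda_j),\qquad
\eta_k=\eta_{k-1}+(o_k-o_{k^-})\,\alpha_{i_k},\qquad\mu=\eta_n+\kappa_r.$$
Define $m\in M$ by
\begin{equation}
\label{eq:Label}
\eta_k-\mu=s_{i_k}(\eta_{k-1}-\mu)+m_k\alpha_{i_k}.
\end{equation}
The linear map $(\bl,o)\mapsto p=(\bl,m)$ is bijective: run \eqref{eq:Label}
downwards from $\eta_n-\mu=-\kappa_r$. So we regard $o$ and $\mu$ as linear
functions of $p\in\sL$, and we set
$$C(p)=\{\zeta\in\cK^n\mid\val A_k^\vee(\zeta)=o_k\text{ for all }k\}.$$
By Lemma~\ref{le:Seed}~(i), the $A_k^\vee$ identify $C(p)$ with
$\prod_kz^{o_k}\cO^\times$. On $C(p)$, equation \eqref{eq:Gauss} shows that
the torus part of $g_k^\vee$ has valuation $\eta_k$ and that
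$\val\tau_k^\vee=m_k+\langle\alpha_{i_k}^\vee,\mu\rangle$. Hence
\begin{equation}
\label{eq:ValY}
\val Y_k^\vee=-\deg_kp\quad\text{on }C(p).
\end{equation}
For $k\in J$, raising $o_k$ by one adds $\alpha_{i_k}$ to $\eta_l$ for
$k\leq l<k^+$ and leaves $\mu$ unchanged. Comparing \eqref{eq:Label} with
\eqref{eq:ek}, we see that it adds $e_k$ to $p$. In other words,
\begin{equation}
\label{eq:Dual}
o(e_k)\text{ is the $k$-th unit vector.}
\end{equation}
The $o_k$ with $k\notin J$ are the coordinates of $\eta_n=\mu-\kappa_r$, so the
$e_k$ generate the kernel of $p\mapsto(\bl,\mu)$.

\subsection{An example}
Take $G=\SL_2(\C)$ and $r=2$, so that $A_1^\vee=\zeta_1$ and
$Y_1^\vee=A_2^\vee=\zeta_1\zeta_2-1$. In the labelling defined below, the
highest weight vector of $V(0,\varpi)$ has $o=(0,1)$ and the lowest weight
vector of $V(\varpi,0)$ has $o=(0,-1)$. To multiply them, we look at maps
$z\mapsto\zeta(z)$ such that $A_2^\vee$ has a zero at $0$ and a pole at $x$,
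and we let $x$ tend to $0$.

The function $\zeta_1$ can vanish only where $A_2^\vee=-1$, and in general
there is one such point near $0$. So there are two limits, $o=(0,0)$ and
$o=(1,0)$. They are the two terms of the relation $x_{-+}=y_{-+}+y_{+-}$ in
\cite{BD}, and of the exchange relation $\zeta_1\zeta_2=1+A_2$.

\subsection{Labelling the cycles}
Let $\bl$ be a tuple of dominant weights and put
$f_j=g_{j\ell}^\vee(\zeta)z^{\kappa_j}$. Then
$$f_{j-1}^{-1}f_j=\bigl(z^{-\kappa_{j-1}}u_j^\vee z^{\kappa_{j-1}}\bigr)\,
z^{\lambda_j}\overline w_0.$$
Let $\Omega_\bl$ be the set of $\zeta\in\cK^n$ for which each factor in
parentheses lies in $N^\vee(\cO)$. Then
$\Omega_\bl=\bigoplus_kz^{\sigma_k}\cO$, where the $\sigma_k$ of the $j$-th
block are the values of the positive coroots on $\kappa_{j-1}$. Since
$\rho(\lambda_j)=-\rho(\kappa_{j-1}+\kappa_j)$, we have
$\sum_k\sigma_k=-\rho(|\bl|+\kappa_r)$. So for $p=(\bl,m)$,
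\begin{equation}
\label{eq:Codim}
\sum_k(o_k-o_{k^-}-\sigma_k)=\rho(|\bl|+\mu).
\end{equation}

The map $\pi_\bl:\Omega_\bl\to\Gr_r^\bl$, $\zeta\mapsto(f_jL_0)_j$, factors
through $\Omega_\bl/z^H\Omega_\bl$ for large $H$. A \emph{cylinder} is the
preimage of a subvariety of such a quotient. Smoothness, tangent spaces and
codimensions are understood in these quotients.

\begin{lemma}
\label{le:Chart}
The map $\pi_\bl$ is smooth. For $Z\in\sZ(\bl)_\mu$, the cylinder
$\pi_\bl^{-1}(Z)$ is nonempty and irreducible, and
$f_r\in N^{-,\vee}(\cK)z^\mu B^\vee(\cO)$ at its general point.
\end{lemma}
\begin{proof}
When the first $j-1$ blocks of $\zeta$ are fixed, the $j$-th block maps
submersively onto the open subset $f_{j-1}N^\vee(\cO)L_{\lambda_j}$ of
$f_{j-1}\Gr^{\lambda_j}$. This gives smoothness.

The set
$$U_\lambda=B^\vee(\cO)z^\lambda\overline w_0B^\vee(\cO)\cong
N^\vee(\cO)z^\lambda\overline w_0\times B^\vee(\cO)$$
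is open in $G^\vee(\cO)z^\lambda G^\vee(\cO)$. Indeed, an element of the open
subset $N^\vee(\cO)z^\lambda G^\vee(\cO)$ can be written $uz^\lambda y$, with
$y$ unique up to left multiplication by $N^\vee(\cO)$, and it lies in
$U_\lambda$ if and only if $y$ lies in the open Bruhat cell modulo $z$.

Fix a chain $[h_1,\ldots,h_r]$. The $(y_1,\ldots,y_r)\in G^\vee(\cO)^r$ such
that $y_{j-1}^{-1}h_jy_j\in U_{\lambda_j}$ for all $j$, with $y_0=1$, form an
open set. It is nonempty exactly when $h_1L_0\in N^\vee(\cO)L_{\lambda_1}$.
Moving the factors in $B^\vee(\cO)$ to the right defines a morphism from this
open set onto the fiber of $\pi_\bl$, with
$f_j\in h_1\cdots h_jy_jB^\vee(\cO)$. So the nonempty fibers are irreducible.
If the chain ends in $T_\mu$, a general $y_r$ gives the stated form of $f_r$.
As $\pi_\bl$ is open, $\pi_\bl^{-1}(Z)$ is irreducible or empty.

Finally, $N^\vee(\cO)L_{\lambda_1}$ is the preimage of the open cell under the
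projection of $\Gr^{\lambda_1}$ to a partial flag variety. This cell is a
neighborhood of the unique $B^{-,\vee}$-fixed point. Since $Z$ is
$B^{-,\vee}$-stable, it meets the image of $\pi_\bl$.
\end{proof}

\begin{lemma}
\label{le:Cyl}
Let $p=(\bl,m)$ and $\mu=\mu(p)$.
\begin{enumerate}
\item
Let $W\subset\Omega_\bl$ be an irreducible closed cylinder of codimension
$\rho(|\bl|+\mu)$ whose general point lies in $C(p)$. Then $C(p)$ is a dense
subset of $W$.
\item
If $C(p)\subset\Omega_\bl$, then $C(p)$ is an irreducible cylinder of
codimension $\rho(|\bl|+\mu)$, and the subscheme of $\Omega_\bl$ defined by
the conditions $A_k^\vee\in z^{o_k}\cO$ is smooth along its open subset $C(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\zeta\in C(p)$, let $S_\zeta\subset\cK^n$ be the preimage of
$\bigoplus_kz^{o_k}\cO$ under the differential of $(A_k^\vee)_k$. This
differential is triangular with diagonal entries $A_{k^-}^\vee$, so
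\eqref{eq:Codim} gives
$$\dim\Omega_\bl/(\Omega_\bl\cap S_\zeta)-\dim S_\zeta/(\Omega_\bl\cap S_\zeta)
=\rho(|\bl|+\mu).$$

(i) The tangent space of $W$ at a general point lies in
$\Omega_\bl\cap S_\zeta$, so it equals $S_\zeta$. Hence the image of
$W\cap C(p)$ is Zariski dense in every truncation of
$\prod_kz^{o_k}\cO^\times$. Each equation of $W$ in $\cK^n$, including those of
$\Omega_\bl$, is a regular function on one such truncation. So it vanishes on
all of $C(p)$.

(ii) The parametrization by $\prod_kz^{o_k}\cO^\times$ shows that $C(p)$ is
irreducible and that each vector of $S_\zeta$ is tangent to a curve in $C(p)$.
The tangent space of the subscheme is $\Omega_\bl\cap S_\zeta$. So at every
point of $C(p)$, the subscheme and its reduction have the same tangent space
$S_\zeta$, of constant codimension.
\end{proof}

Let $\sP$ be the set of $p=(\bl,m)$ such that $\bl$ is dominant,
$C(p)\subset\Omega_\bl$, and $f_rL_0\in T_{\mu(p)}$ at the general point of
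$C(p)$.

\begin{proposition}
\label{pr:Label}
There is a bijection $p\mapsto Z_p$ from $\sP$ onto the set of all MV cycles
in all $\Gr_r^\bl$, such that $Z_p\in\sZ(\bl)_{\mu(p)}$ and such that
$\pi_\bl^{-1}(Z_p)$ and $C(p)$ have the same closure. The map
$(\deg_k)_k:\sP\to\Z^J$ is onto.
\end{proposition}
\begin{proof}
Let $Z\in\sZ(\bl)_\mu$, and define $p$ by taking for $o_k$ the generic
valuation of $A_k^\vee$ on $\pi_\bl^{-1}(Z)$. It is finite, because no nonzero
polynomial in $\zeta$ vanishes on a nonempty cylinder. Lemma~\ref{le:Chart}
gives $\mu(p)=\mu$, so Lemma~\ref{le:Cyl}~(i) applies to the closure of
$\pi_\bl^{-1}(Z)$. Conversely, let $p\in\sP$. By Lemma~\ref{le:Cyl}~(ii),
$C(p)$ has the same codimension as $\pi_\bl^{-1}(\pr^{-1}(T_\mu))$, so it is
dense in the closure of one component.

By \eqref{eq:ValY}, the values $\deg_kp$ depend only on $o$, and any values
are attained by some $o$. The torus $T^\vee$ rescales the coordinates by the
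rule $t\,g_k^\vee(\zeta)\in g_k^\vee(t\cdot\zeta)T^\vee$. This action rescales
the $A_k^\vee$, fixes the $Y_k^\vee$ and conjugates $u_1^\vee$. For given $o$,
the poles of the $u_j^\vee$ and of the factor $n^+$ in the Gauss decomposition
of $g_n^\vee$ are bounded. Acting by $z^\nu$ with $\nu$ very dominant, we may
thus assume that $u_1^\vee\in N^\vee(\cO)$ for all loops with valuations $o$.
Now choose $\kappa_1,\ldots,\kappa_r$ so antidominant that the elements
$z^{-\kappa_{j-1}}u_j^\vee z^{\kappa_{j-1}}$ and $z^{-\kappa_r}n^+z^{\kappa_r}$
lie in $N^\vee(\cO)$. The weights $\lambda_j=w_0\kappa_j-\kappa_{j-1}$ are
dominant, and $(\bl,o)$ defines an element of $\sP$.
\end{proof}

\subsection{The initial cluster}
\begin{proposition}
\label{pr:Init}
Given an elementary datum, set $m_l=\langle\alpha_{i_l}^\vee,\omega\rangle$ for
$l\leq k$ and $m_l=0$ for $l>k$. Then $p=(\bl,m)$ lies in $\sP$, and
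$\Psi(\langle Z_p\rangle)$ is a nonzero multiple of $X^m=\Delta_\omega(g_k)$.
\end{proposition}
\begin{proof}
For $a\in\cO^n$, consider in $G^\vee(\cK)$ the product
$$z^\xi\,\varphi_{i_1}(a_1)\cdots\varphi_{i_k}(a_k)\,z^{-\omega}\,
\varphi_{i_{k+1}}(a_{k+1})\cdots\varphi_{i_n}(a_n).$$
Let $\gamma_l$ be the partial product up to $\varphi_{i_l}(a_l)$, with the
factor $z^{-\omega}$ included when $l\geq k$. Moving the powers of $z$ to the
right gives $\gamma_l=g_l^\vee(\zeta)z^{\psi_l}$, where
$$\psi_0=\xi,\quad\psi_k=s_{i_k}\psi_{k-1}-\omega,\quad
\psi_l=s_{i_l}\psi_{l-1}\ \ (l\neq k),\quad
\zeta_l=z^{\langle\alpha_{i_l}^\vee,\psi_{l-1}\rangle}a_l.$$
Let $W$ be the lattice formed by these $\zeta$.

Put $f'_{j-1}=\gamma_{(j-1)\ell}\,z^{-\nu_+}$ and $f'_s=\gamma_{s\ell}$ for
$s\neq j-1$. Then $f'_0=1$, and
$(f'_{s-1})^{-1}f'_s\in N^\vee(\cO)z^{\lambda_s}\overline w_0$ for all $s$. This
is immediate for $s\neq j$. For $s=j$, the element has the form
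$$z^{\nu_+}u'z^{-w\omega}u''\overline w_0=
\bigl(z^{\nu_+}u'z^{-\nu_+}\bigr)\bigl(z^{\nu_-}u''z^{-\nu_-}\bigr)
z^{\nu_-}\overline w_0$$
with $u',u''\in N^\vee(\cO)$. As $f'_s\in g_{s\ell}^\vee(\zeta)z^\Lambda$, it
follows that $f'_s=f_s$. Hence $W\subset\Omega_\bl$ and $\psi_n=\kappa_r$.

If $b\in B^\vee(\cO)$, then
$b\,\varphi_{i_l}(a_l)\in N^{-,\vee}(\cO)B^\vee(\cO)$ for general $a_l$. Also
$B^\vee(\cO)z^{-\omega}\subset z^{-\omega}B^\vee(\cO)$. By induction, for
general $a$ we have $\gamma_l\in N^{-,\vee}(\cK)z^{\xi_l}B^\vee(\cO)$, where
$\xi_l=\xi$ for $l<k$ and $\xi_l=\xi-\omega$ for $l\geq k$. The generic
valuations on $W$ therefore satisfy
$$\eta_l=\xi_l-\psi_l,\qquad\mu=\xi-\omega,\qquad
o_l-o_{l^-}=\langle\alpha_{i_l}^\vee,\psi_{l-1}\rangle.$$
Equation \eqref{eq:Label} returns the stated $m$, and \eqref{eq:Codim} shows
that $W$ has codimension $\rho(|\bl|+\mu)$. So $p\in\sP$ and $C(p)$ is dense
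in $W$, by Lemma~\ref{le:Cyl}~(i). Since $\gamma_nL_0\in z^\xi\Gr^{\omega^*}$,
Lemma~\ref{le:PRV} applies to $Z_p$.
\end{proof}

We use two families of elementary data. For each block and each $i$, take
$\omega=0$ and $\nu_\pm=\varpi_i$. Then $m=0$, and the tuples $\bl$ form a basis
of $\Lambda^r$. For each $k$, take $\omega=\varpi_{i_k}$ and one choice of
$\nu_\pm$. Then $X^m=A_k$. Together, the resulting elements of $\sP$ form a
basis $\sB$ of $\sL$.

\subsection{Collisions}
Fix $p=(\bl,m)$ and $p'=(\bl',m')$ in $\sP$; primes indicate the data attached
to $p'$. Write
$\langle Z_p\rangle\langle Z_{p'}\rangle=\sum_{q\in\sP}c_q\langle Z_q\rangle$,
and set $c_q=0$ for $q\notin\sP$.

\begin{proposition}
\label{pr:Coll}
\begin{enumerate}
\item
If $c_q\neq0$, then $q=p+p'+e(d)$ with $d\in\NN^J$, and there is a
configuration of type $(p,p',d)$.
\item
We have $p+p'\in\sP$ and $c_{p+p'}=1$.
\item
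If $\deg_kp=-1$ and $\deg_kp'=1$, then $c_{p+p'+e_k}\in\{0,1\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $H$ so large that the finitely many maps and cylinders used below are
defined modulo $z^H$. Let $\mathcal E$ be the affine space of pairs $(x,a)$,
where $x\in\C$ and $a$ is an $n$-tuple of polynomials in $z$ of degree at most
$2H$. Put $\zeta_k=z^{\sigma_k}(z-x)^{\sigma'_k}a_k$. Map $\mathcal E$ to
$\mathcal G$ by
$$(x,a)\mapsto\bigl[u_1^\vee(a)z^{\lambda_1},\ (z-x)^{\lambda'_1}\overline w_0,\
\ldots,\ u_r^\vee(a)z^{\lambda_r},\ (z-x)^{\lambda'_r}\overline w_0\bigr].$$
The product of the first $2j$ entries is
$g_{j\ell}^\vee(\zeta)z^{\kappa_j}(z-x)^{\kappa'_j}$. So over $x=0$ the map is
$\pi_{\bl+\bl'}$, with values in the open set of (M2). Over $x\neq0$ it is
$\pi_\bl\times\pi_{\bl'}$, applied to the expansions of $\zeta$ at $0$ and at
$x$. By Lemma~\ref{le:Chart} and the Chinese remainder theorem, the map is
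smooth on each fiber, hence smooth.

Let $\mathcal X^\circ$ be the set of $(x,a)$ such that $x\neq0$ and the
expansions of $\zeta$ at $0$ and $x$ lie in $C(p)$ and $C(p')$. Its closure
$\mathcal X$ is an irreducible variety, stable under the translations
$a\mapsto a+z^H(z-x)^Ht$ with $t\in\C^n$. Let $\mathcal X_0$ be the subscheme
$x=0$ of $\mathcal X$. Pulling back Proposition~\ref{pr:Fusion}, we get
$$[\mathcal X_0]=\sum_qc_q\,\bigl[\,\overline{C(q)}\,\bigr],$$
where cylinders are identified with their traces on the fiber $x=0$ of
$\mathcal E$. Divisibility by a monic polynomial is a closed condition, so on
$\mathcal X$ we can write
\begin{equation}
\label{eq:Factor}
A_k^\vee(\zeta)=z^{o_k}(z-x)^{o'_k}P_k(z),\qquad P_k\in\C[\mathcal X][z].
\end{equation}

Let $\mathcal U\subset\mathcal X^\circ$ be the constructible set where
$\prod_kP_k$ has only simple roots. It is dense. Indeed, start from any point
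of $\mathcal X^\circ$ and apply the translations above. The map
$(z,t)\mapsto\zeta(z)$ is a submersion from $(\C\setminus\{0,x\})\times\C^n$ to
$\C^n$, and the hypersurface $\prod_kA_k^\vee=0$ is reduced by
Lemma~\ref{le:Seed}~(i). So for general $t$, the curve $z\mapsto\zeta(z)$ meets
this hypersurface transversally at smooth points.

(i) At a point of $C(q)$, the polynomial $P_k$ vanishes at $0$ to the order
$d_k=o_k(q)-o_k-o'_k\geq0$. The product respects the gradings by $\bl$ and
$\mu$, so $d_k=0$ for $k\notin J$. By \eqref{eq:Dual}, $q=p+p'+e(d)$.

Choose a formal arc in $\mathcal X$ with closed point in $C(q)$ and generic
point in $\mathcal U$. Then $x$ becomes an element of
$\mathfrak m\setminus\{0\}$, and $P_k$ has exactly $d_k$ roots in $\mathfrak m$.
Give them the color $k$. All these roots are distinct from each other and from
$0$ and $x$. They form a set $D$, and
$$\val P_l(y)=\sum_{y'\in D,\ k(y')=l}\val(y-y')\qquad(y\in\mathfrak m).$$
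If $y\in D$ has color $k$, then $A_k^\vee$ vanishes at $\zeta(y)$ and no other
$A_l^\vee$ does. By Lemma~\ref{le:Seed}~(ii), $Y_k^\vee(\zeta(y))=-1$, which
has valuation zero. On the other hand, $Y_k^\vee$ is a monomial in the
$A_l^\vee$ with $l\neq k$. By \eqref{eq:ValY}, \eqref{eq:Dual} and
\eqref{eq:Factor}, its valuation at $\zeta(y)$ is the opposite of the left-hand
side of \eqref{eq:Bal}. So we have a configuration.

(ii) Given polynomials $h_k(z)$ with $h_k(0)\neq0$, define $\zeta$ by
$A_k^\vee(\zeta)=z^{o_k}(z-x)^{o'_k}h_k(z)$. The corresponding $a_k$ are
rational in $(x,z)$. They have no pole along $z=0$ or $z=x$, because
$C(p)\subset\Omega_\bl$ and $C(p')\subset\Omega_{\bl'}$. So they lie in
$\C[x,z][1/\prod_kh_k]$. Setting $x=0$ and varying the $h_k$, we obtain a
$z$-adically dense subset of $C(p+p')$. Hence
$C(p+p')\subset\Omega_{\bl+\bl'}$.

Reducing the $a_k$ modulo $z^H(z-x)^H$ gives a section of $\mathcal X$ near
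$x=0$. It follows that $C(p+p')\subset\mathcal X_0$. By
Lemma~\ref{le:Cyl}~(ii) the codimensions agree, so $C(p+p')$ is dense in a
component. Thus $p+p'\in\sP$ and $c_{p+p'}\geq1$. By \eqref{eq:Factor},
$\mathcal X_0$ is a closed subscheme of the scheme that
Lemma~\ref{le:Cyl}~(ii) attaches to $p+p'$. So the multiplicity is one.

(iii) Let $q=p+p'+e_k$ and assume $c_q\neq0$. We work in the analytic local
ring of $\mathcal X$ at a general point of $C(q)$. There $P_k$ has a simple
root $y$ in the maximal ideal, and $P_l(0)$ is a unit for $l\neq k$. By
\eqref{eq:ValY},
$$Y_k^\vee(\zeta)=\frac z{z-x}\,h(z),$$
where $h$ is a nontrivial Laurent monomial in the $P_l$ with $l\neq k$. The
relation $Y_k^\vee(\zeta(y))=-1$ holds on $\mathcal U$, so $y\,(1+h(y))=x$
identically. The leading coefficients of the $A_l^\vee$ are arbitrary on
$C(q)$, so $1+h(y)$ is a unit. Hence $y=0$ on the scheme $\mathcal X_0$. Thus
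$\mathcal X_0$ is locally a closed subscheme of the scheme that
Lemma~\ref{le:Cyl}~(ii) attaches to $q$, and $c_q=1$.
\end{proof}

\subsection{Conclusion}
\begin{theorem}
\label{th:Main}
There is a character $\chi:\Lambda^r\times\Lambda\to\C^\times$ such that
$$\Psi(\langle Z_p\rangle)=\chi(\bl,\mu(p))\,\vartheta_m\qquad
\text{for all }p=(\bl,m)\in\sP.$$
The theta functions which occur are exactly those that belong to $\C[\zeta]$,
and they form a basis of this algebra. For all $p,p'\in\sP$,
$$\langle Z_p\rangle\langle Z_{p'}\rangle=
\sum_d\br(p,p';d)\,\langle Z_{p+p'+e(d)}\rangle.$$
\end{theorem}
\begin{proof}
By Lemma~\ref{le:Psi}, sending $v\in V(\bl)$ to $X^\bl\Psi(v)$ embeds $R$ in
$\C[\sL]$. By Proposition~\ref{pr:Init}, there is a character $\chi$ of $\sL$
such that the elements $b_p=\chi(p)^{-1}X^\bl\Psi(\langle Z_p\rangle)$ satisfy
$b_p=X^p$ for $p\in\sB$. Their structure constants are
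$c(p,p';d)=\chi(e(d))\,c_{p+p'+e(d)}$.

We apply Proposition~\ref{pr:Rig}. Hypothesis (i) comes from
Proposition~\ref{pr:Label} and the choice of $\sB$. Hypothesis (ii) and the
stability of $\sP$ under addition come from Proposition~\ref{pr:Coll}.
Hypothesis (iii) comes from Lemma~\ref{le:Seed}~(ii) and Lemma~\ref{le:Psi}.
Hence $b_p=\vartheta_p$ and $c(p,p';d)=\br(p,p';d)$.

For $k\in J$, choose $p,p'\in\sP$ with $\deg_kp=-1$ and $\deg_kp'=1$. By (T1),
$\vartheta_{p+p'+e_k}$ has coefficient one in $\vartheta_p\vartheta_{p'}$. So
$\chi(e_k)\,c_{p+p'+e_k}=1$, and Proposition~\ref{pr:Coll}~(iii) forces
$\chi(e_k)=1$. Thus $\chi$ factors through $p\mapsto(\bl,\mu)$, and it extends
to $\Lambda^r\times\Lambda$. This proves both formulas. The $\vartheta_m$
obtained span $\C[\zeta]$ by Lemma~\ref{le:Psi}. Since theta functions are
linearly independent, no other one lies in $\C[\zeta]$.
\end{proof}

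Conjugating the root homomorphisms of $G$ by $t\in T$ leaves the polynomials
$A_k$ unchanged and multiplies $\Psi$ by $(|\bl|-\mu)(t)$ on $V(\bl)_\mu$.
Rescaling the covectors in the definition of $\Psi$ multiplies it by any
character of $\bl$. So we can arrange that $\chi=1$. With (T3), this gives the
theorem of the introduction.

For $r=1$, the MV basis of $\C[N]$ is defined in \cite{BKK} as the set of
functions $u\mapsto v_\lambda^*(u\langle Z\rangle)$. These are the functions
$\Psi(\langle Z\rangle)$ in the variable $u=u_1^{-1}$. In this variable the
$A_k$ form a cluster of the usual cluster structure on $\C[N]$, namely the one
obtained by reversing the order of the dual PBW generators (\cite{GLS},
sect.~13, and \cite{GY}). The overall sign of the exchange matrix is the one
fixed by \eqref{eq:ek}. Since $\Psi(v_\lambda)=1$, the character $\chi$ depends
only on $\lambda-\mu$ and is absorbed by the root vectors.

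\begin{corollary}
For a suitable choice of the simple root vectors, the MV basis of $\C[N]$ is
its theta basis. In particular, it contains all cluster monomials.
\end{corollary}

Finally, we explain how to recover the theorem of \cite{BD}. Let $G=\SL_2(\C)$,
let $F_j$ be the first column of $g_j$ for $0\leq j\leq r$, and let $F_{r+1}$ be
the second basis vector of $\C^2$. Then $A_k=\det(F_k,F_{r+1})$, so the seed is
that of a triangulated $(r+2)$-gon. The cluster monomials are the products of
determinants $\det(F_a,F_b)$ along noncrossing chords. By sect.~2.2 of
\cite{BD}, each dual canonical basis vector $y_w$ of $V(\varpi)^{\otimes r}$ is
sent by $\Psi$ to such a product, up to sign. By Theorem~\ref{th:Main}, it is
proportional to an MV vector. Both bases are unitriangular with respect to the
standard tensor basis, for the same order, so they are equal. The case of
arbitrary highest weights follows by Cartan projection, as in \cite{BD}.

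\end{document}
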